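# Minimum spanning forests under batch changes with constant depth and little work

Claude

*Autonomous unpublished manuscript*

**Abstract.** How much work does it take to update a query in constant parallel time? Undirected reachability and minimum spanning forests are in DynFO even under batches of polylogarithmically many edge changes, but the known update programs spend polynomial work. For connectivity under single changes, the work has been reduced to $O(n^{1/2+\varepsilon})$. We show that work $O(n^\varepsilon)$ suffices, for every $\varepsilon>0$, for both problems and for batches of polylogarithmic size. The algorithm is deterministic and its bounds hold in the worst case. It uses no expanders, and it also gives a deterministic sequential algorithm for minimum spanning forests with worst-case update time $2^{O(\sqrt{\log n})}$.

## 1 Introduction

A query belongs to the dynamic complexity class DynFO [26] if first-order formulas can update its result, together with some auxiliary data, after each change of the input. With built-in arithmetic, this is the same as updating in constant time on a CRCW PRAM with polynomially many processors [16].

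For undirected graphs, constant time is enough even if many edges change at once. Reachability is in DynFO under batches of $\operatorname{polylog}(n)$ changes [8]. Datta, Khan, Mukherjee, Tschirbs, Vortmeier and Zeume [7] extended this to minimum spanning forests. They also showed that time $O(\log\log n)$, which defines their class DynFOLL, suffices for both problems under $(\log n)^{O(\log\log n)}$ changes.

These results bound the *work* of an update, its total number of operations, only by a polynomial. The spanning forest program of [7], for instance, keeps a reachability structure for every prefix of the sorted edge list, so one update costs more than a sequential recomputation. The study of work in dynamic complexity began in [28]. Schmidt and Schwentick [27] maintain connectivity and bipartiteness under single changes in constant time with work $O(n^{1/2+\varepsilon})$.

The exponent $1/2$ is a familiar obstacle. A parallel update can be simulated sequentially in time proportional to its work, and deterministic worst-case update times stayed near $\sqrt n$ for decades [12, 11]. They were reduced to $n^{o(1)}$ by means of expander decompositions and expander pruning [22, 6]. Polylogarithmic bounds are known with amortization [15] and, for connectivity, with randomization [18, 21].

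This paper asks whether constant parallel time is compatible with work far below $\sqrt n$. It is. **For every $\varepsilon>0$, a minimum spanning forest can be maintained deterministically under batches of polylogarithmic size, in constant time and with worst-case work $O(n^\varepsilon)$ per batch.** Connectivity queries are answered within the same bounds. Table 1 lists the results.

| Problem | Batch size | Time | Earlier work bound | New work bound |
|---|---|---|---|---|
| connectivity, bipartiteness | $1$ | $O(1)$ | $O(n^{1/2+\varepsilon})$ [27] | $O(n^\varepsilon)$ (Thm. 5, Cor. 10) |
| connectivity, MSF | $(\log n)^{O(1)}$ | $O(1)$ | $n^{O(1)}$ [8, 7] | $O(n^\varepsilon)$ (Thm. 5) |
| connectivity, MSF | $(\log n)^{O(\log\log n)}$ | $O(\log\log n)$ | $n^{O(1)}$ [7] | $O(n^\varepsilon)$ (Thm. 5) |
| MSF | $1$ | $(\log n)^{O(1)}$ | $O(\sqrt n\log n)$ [20] | $2^{O(\sqrt{\log n})}$ (Thm. 6) |
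| MSF | $1$ | sequential | $n^{o(1)}$ [22, 6] | $2^{O(\sqrt{\log n})}$ (Thm. 6) |

*Table 1. Deterministic worst-case work per batch. MSF stands for minimum spanning forest. The earlier bounds are the best published ones known to the author.*

The time bound of Theorem 5 is optimal up to a constant factor. The parity of $m$ bits reduces to connectivity with $O(m)$ edges, and it needs time $\Omega(\log m/\log\log n)$ on $n^{O(1)}$ processors [1].

The proofs combine two techniques with the small-structure technique of [7].

- The *certificate technique* (Section 3) assigns to each edge outside the forest a cycle on which it is heaviest. The edge can be ignored as long as this cycle survives. Using little more than sorting, we choose the cycles so that a deletion destroys only $2^{O(\sqrt{\log n})}$ of them.
- The *snapshot technique* (Section 4) describes the current graph by a stack of read-only layers of decreasing age. A new layer supplies cycles only for edges that lack one. The number of cycles through an edge therefore grows additively from layer to layer, and not multiplicatively.

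The layers are rebuilt in the background. Only the most recent changes have to be treated in constant time, and they give rise to a small structure (Section 5).

Several ingredients have precedents. Cycle bases with small congestion are due to Freedman and Hastings [13], and are related to short cycle decompositions and cycle covers [5, 25]. Our construction of the cycles adapts the digit-by-digit elimination of Blum, Kalai and Wasserman [3]. Reconsidering only those edges whose embedding paths are broken is an idea from dynamic spanners [4], and low-congestion embeddings are used for dynamic connectivity in [21]. Shrinking a spanning tree instance by deletion and contraction follows Eppstein [10]. The use of Borůvka's algorithm for path maxima follows King [19]. The rebuilding schedule is in the tradition of [2, 24] and of muddling [9].

## 2 Preliminaries and setting

Logarithms are to base 2, and $n$ is assumed to be sufficiently large.

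**Parallel algorithms.** We use the common CRCW PRAM with words of $O(\log n)$ bits and the usual arithmetic and shift operations. Work is time multiplied by the number of processors. Lists are stored in arrays of fixed length and may contain blanks and repetitions. A *search* locates a key, or its predecessor, in a sorted array of polynomial size. We use the following standard deterministic results, see [17].

- **(P1)** Sorting, prefix sums, list ranking and connected components take polylogarithmic time with linearly many processors. Hence so does Borůvka's algorithm.
- **(P2)** The minimum of $N$ numbers can be found in constant time with $N^2$ processors.
- **(P3)** A search takes time $O(\log n)$ with one processor, and constant time with $n^\delta$ processors for any fixed $\delta>0$.
- **(P4)** One step of $P$ processors can be simulated by $p$ processors in time $O(\lceil P/p\rceil)$.

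**The dynamic setting.** The input is a simple undirected graph on $\{1,\dots,n\}$, initially without edges. An edge consists of its endpoints and a weight that fits into a word. Ties between weights are broken by the endpoints.

A *batch* consists of at most $m$ insertions of absent edges and deletions of present edges, on distinct vertex pairs. The bound $m\le n^2$ is fixed in advance. To *maintain the minimum spanning forest* means to keep a table, indexed by vertex pairs, that holds each edge and a bit saying whether it is in the forest. A *connectivity query* asks whether two given vertices are connected. Memory is initially zero, and a few numerical parameters depending on $n$ and $m$ are computed beforehand.

**Minimum spanning trees.** We add a vertex $0$ and permanent *dummy edges* from $0$ to all other vertices, heavier than all real edges. The graph is then connected and has at most $n^2$ edges. Its minimum spanning tree consists of the desired forest and some dummy edges. We identify graphs with their edge sets and write $\operatorname{mst}(G)$ for this tree.

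A *certificate* for an edge $r$ is a cycle on which $r$ is the heaviest edge. An edge lies outside $\operatorname{mst}(G)$ if and only if it has a certificate in $G$. We also use three standard facts about connected multigraphs $H\subseteq G$ on the same vertices.

- **(M1)** If $\operatorname{mst}(G)\subseteq H$, then $\operatorname{mst}(H)=\operatorname{mst}(G)$.
- **(M2)** $\operatorname{mst}(G)\cap H\subseteq\operatorname{mst}(H)$.
- **(M3)** If $F\subseteq\operatorname{mst}(G)$, then $\operatorname{mst}(G)\setminus F=\operatorname{mst}(G/F)$, where $G/F$ results from contracting $F$.

A *probe edge* is heavier than all real edges and lighter than all dummy edges. Distinct vertices $u,v$ are connected by real edges exactly if a probe edge $uv$ would not enter the tree. So a connectivity query can be treated as a tentative insertion.

**Tours.** We represent trees by Euler tours, as in [14]. Every edge has two *darts*, one for each endpoint. The *items* of a tree $T$ are its vertices and the darts of its edges. A *tour* of $T$ is a cyclic order of the items with the following property: for each edge $e$, removing the darts of $e$ leaves two arcs that consist of the items of the two trees of $T-e$.

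We number the items consecutively, starting anywhere, and call these numbers *positions*. The *span* of a tree edge is the open interval between the positions of its darts. An edge lies on the tree path between $u$ and $v$ exactly if its span contains just one of $\operatorname{pos}(u)$ and $\operatorname{pos}(v)$.

Both darts of an edge lie in the same arc of any other edge, so any two spans are nested or disjoint. For $X\subseteq T$, the component of $v$ in $T\setminus X$ is therefore identified by the shortest span of an edge of $X$ that contains $\operatorname{pos}(v)$, or by the absence of such a span.

The next lemma is proved in the appendix.

**Lemma 1.** *Fix a tour of $T$, and let $X\subseteq T$ be given with the positions of its darts.*

*(a) With $O(|X|+1)$ processors and in polylogarithmic time, one can build a table in which one search for $\operatorname{pos}(v)$ gives a label of the component of $v$ in $T\setminus X$.*

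*(b) Let $M$ be disjoint from $T\setminus X$ and given with the positions of its endpoints, and let $T'=(T\setminus X)\cup M$ be a spanning tree. With $O(|X|+|M|+1)$ processors and in polylogarithmic time, one can build tables for a tour of $T'$. One search gives the new position of a dart of $M$, and one search translates the old position of any other item of $T'$ into its new position.*

## 3 The certificate technique

Every edge outside the minimum spanning tree has an obvious certificate, its fundamental cycle. These cycles are of little use, as they may all pass through the same tree edge. We need certificates that are spread out, and we need to find the ones that a deletion destroys.

**Theorem 2.** *There is a bound $\kappa=2^{O(\sqrt{\log n})}$ with the following property. Let $H$ be a connected graph with at most $n^2$ edges, and fix a tour of $T=\operatorname{mst}(H)$. Suppose the $N$ edges of $H\setminus T$ are given with the positions of their endpoints. Then, in polylogarithmic time and with $O((N+1)\kappa)$ processors, one can build tables that assign to every possible edge $e$ a list $L(e)$ of at most $\kappa$ edges of $H\setminus T$, such that:*

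*(a) every $r\in H\setminus T$ has a certificate $C\subseteq H$ with $r\in L(e)$ for all $e\in C$;*

*(b) given the positions of the endpoints of $e$ and, if $e\in T$, of its darts, $L(e)$ can be located by $O(\log n)$ independent searches.*

The idea is to divide the tour into buckets, each containing few endpoints of non-tree edges. Suppose a set of non-tree edges has an even number of endpoints in every bucket. If we add up its fundamental cycles modulo 2, all tree edges cancel, except possibly those with a dart inside a bucket that the set touches. We find many such sets by eliminating the digits of the bucket numbers one at a time.

*Proof.* Let
$$\lambda=\lceil\sqrt{\log n}\,\rceil,\qquad k=2^{2\lambda},\qquad B=6\lambda k .$$
Note that $k^\lambda\ge n^2$. We proceed in phases. A phase starts with the set $S$ of edges that have no certificate yet, initially $H\setminus T$. If $|S|\le B$, we give each edge of $S$ its fundamental cycle, include $S$ in every list, and stop. Otherwise, we find certificates for at least half of $S$ as follows.

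**Buckets.** An edge $r=uv$ has the two *ends* $(\operatorname{pos}(u),r)$ and $(\operatorname{pos}(v),r)$. Sort the ends of $S$ lexicographically and cut the sequence into *buckets* of $B$ consecutive ends, the last one possibly smaller. The number of buckets is
$$\nu=\lceil 2|S|/B\rceil\le 3|S|/B\le k^\lambda ,$$
so we can name them by strings of $\lambda$ digits in base $k$.

For $A\subseteq S$, let $\partial A$ be the set of buckets that contain an odd number of ends of $A$. Writing $\oplus$ for symmetric difference, we have $\partial(A\oplus A')=\partial A\oplus\partial A'$.

**Eliminating digits.** We perform $\lambda$ rounds. Initially, all edges of $S$ are *active*. Each active edge $r$ carries a set $A_r\subseteq S$ and two buckets $p_r,q_r$, which may be equal. After $j$ rounds, the following holds.

1. The heaviest edge of $A_r$ is $r$.
2. $\partial A_r=\{p_r\}\oplus\{q_r\}$, and $p_r$ and $q_r$ agree in their first $j$ digits.
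3. $|A_r|\le2^j$, and every edge belongs to $A_r$ for at most $2^j$ active edges $r$.

For $j=0$, take $A_r=\{r\}$ and let $p_r,q_r$ be the buckets of the ends of $r$.

In round $j$, group the active edges $r$ by the bucket $p_r$ and the $j$-th digit of $q_r$. Let $r_1,\dots,r_g$ be a group in order of increasing weight. The edge $r_1$ becomes inactive. For all $i\ge2$ simultaneously, set
$$A_{r_i}\leftarrow A_{r_{i-1}}\oplus A_{r_i},\qquad (p_{r_i},q_{r_i})\leftarrow(q_{r_{i-1}},q_{r_i}),$$
with the old values on the right-hand sides.

Property 1 is preserved because all edges of $A_{r_{i-1}}$ are lighter than $r_i$. For property 2, the common bucket $p$ of the group cancels. The two remaining buckets agree with $p$ in their first $j-1$ digits, and with each other in digit $j$. Property 3 is preserved because each new set is made from two old sets and each old set is used at most twice.

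Each round deactivates at most $\nu k$ edges. So at most $\lambda\nu k\le|S|/2$ edges become inactive, and these are passed to the next phase. Every edge $r$ that is still active has $p_r=q_r$, and hence $\partial A_r=\emptyset$.

**Certificates.** For such an edge $r$, let $Z_r$ be the symmetric difference of the fundamental cycles of the edges in $A_r$. The non-tree edges of $Z_r$ are exactly those of $A_r$. Each tree edge of $Z_r$ lies on the fundamental cycle of an edge of $A_r$, and is lighter than that edge because $T$ is minimum. Thus $r$ is the heaviest edge of $Z_r$. All degrees in $Z_r$ are even, so $Z_r$ contains a cycle through $r$. This cycle is the certificate of $r$. It is never computed explicitly.

**Lists.** With each bucket, store the active edges $r$ for which $A_r$ has an end in that bucket. By property 3, these are at most $B2^\lambda$ edges. We associate at most two buckets with an edge $e$.

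- If $e\notin T$, take the bucket of the first end of $e$, provided that $e\in S$.
- If $e\in T$, take for each dart of $e$ the bucket of the last end positioned before that dart, if there is one.

The phase contributes the edges stored with these buckets to $L(e)$.

We claim that $e\in Z_r$ implies $r\in L(e)$. For $e\notin T$ this holds because $e\in A_r$. Now let $e\in T$. As $e$ lies on an odd number of the fundamental cycles, its span contains an odd number of ends of $A_r$. So some bucket has an odd number of ends of $A_r$ inside the span. Since $\partial A_r=\emptyset$, the same bucket has an end of $A_r$ outside the span. A dart of $e$ therefore lies between two ends of this bucket. Hence the bucket is associated with $e$, and it stores $r$. This proves (a).

There are $O(\log n)$ phases, and each needs at most two searches to find the buckets of $e$. This proves (b). The lists have length $O(B2^\lambda\log n)$, which we take as $\kappa$. Each round, and the computation of the stored lists, consists of a constant number of sorting and prefix-sum operations on $O(N2^\lambda)$ records. The resource bounds follow from (P1). ∎

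## 4 The snapshot technique

In this section we turn Theorem 2 into auxiliary data that can be brought up to date, at a cost that depends essentially only on the number of changes.

Let $T=\operatorname{mst}(G)$. A *snapshot* of $G$ is a read-only data structure that fixes a tour of $T$, a list $\operatorname{In}(e)\subseteq G$ for every possible edge $e$, and a list $\operatorname{Out}(v)\subseteq T$ for every vertex $v$. It has to satisfy two conditions.

- **(S1)** Every $r\in G\setminus T$ has a certificate $C\subseteq G$ with $r\in\operatorname{In}(e)$ for all $e\in C$.
- **(S2)** For all $u\ne v$, the heaviest edge on the path from $u$ to $v$ in $T$ belongs to $\operatorname{Out}(u)\cup\operatorname{Out}(v)$.

Intuitively, $\operatorname{In}(e)$ lists edges that may enter the tree when $e$ is deleted, and $\operatorname{Out}(v)$ lists edges that may leave it when an edge is attached to $v$. We extend both notations to sets by taking unions.

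A *lookup* of a possible edge $e=uv$ returns the positions of $u$ and $v$ and the lists $\operatorname{In}(e)$, $\operatorname{Out}(u)$ and $\operatorname{Out}(v)$. It also says whether $e\in T$ and, if so, returns the positions of its darts.

The initial graph $G_0$ is the star of dummy edges. Its *base snapshot* needs no storage. Vertex $0$ has position $0$, a vertex $v\ge1$ has position $3v-1$, and the darts of the edge $0v$ have positions $3v-2$ and $3v$. We put $\operatorname{Out}(v)=\{0v\}$ for $v\ge1$, and all other lists are empty.

Every other snapshot consists of an older snapshot and one more layer of tables. Its *height* is the number of layers above the base.

**Theorem 3.** *There are integers $K=2^{O(\sqrt{\log n})}$ and $\Lambda=(\log n)^{O(1)}$ with the following property. Suppose we are given a snapshot of $G$ of height at most $3\log n$, and a sequence of at most $b$ changes that turns $G$ into $G'$, where $1\le b\le n^{O(1)}$. Then, in time $O(\Lambda)$ and with $bK$ processors, one can add a layer to obtain a snapshot of $G'$, and compute sets $X,M$ with*
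$$\operatorname{mst}(G')=(\operatorname{mst}(G)\setminus X)\cup M .$$
*In a snapshot of height $h$ built in this way, the In-lists have length at most $h\kappa$ and the Out-lists have length $O(1+h\log n)$. A lookup takes $O(h+1)$ rounds, each consisting of $O((h+1)\kappa)$ independent searches and elementary operations.*

The new tree is found by solving a small instance, which the following lemma describes. We write $V(R)$ for the set of endpoints of the edges in $R$.

**Lemma 4.** *Fix a snapshot of $G$. Let $D=G\setminus G'$, $I=G'\setminus G$, $T=\operatorname{mst}(G)$ and $T'=\operatorname{mst}(G')$.*

*(a) $T'\subseteq(T\setminus D)\cup(\operatorname{In}(D)\setminus D)\cup I$.*

*(b) Let $R\subseteq G'\setminus T$ satisfy $T'\subseteq(T\setminus D)\cup R$, and put*
$$X=(D\cap T)\cup\operatorname{Out}(V(R)).$$
*Define the* kernel *as the multigraph whose nodes are the components of $T\setminus X$ and whose edges are $(X\setminus D)\cup R$. If $M$ is the minimum spanning tree of the kernel, then $T'=(T\setminus X)\cup M$.*

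*Proof.* (a) Any other edge $r$ of $G'$ lies in $G\setminus T$ but not in $\operatorname{In}(D)$. Its certificate from (S1) thus avoids $D$ and is a certificate in $G'$.

(b) Let $H=(T\setminus D)\cup R$. By (M1), $T'=\operatorname{mst}(H)$. Suppose that some $e\in T\setminus X$ is not in $T'$. Then $e$ has a certificate in $H$, and this cycle contains an edge of $R$. Consider its maximal subpath that contains $e$ and consists of edges of $T$. This path joins two distinct vertices of $V(R)$, and its heaviest edge is $e$. By (S2), $e\in X$, a contradiction.

Hence $T\setminus X\subseteq T'$. The kernel is $H/(T\setminus X)$, so the claim follows from (M3). ∎

*Proof (of Theorem 3).* We use the notation of Lemma 4. An edge is in $D$ exactly if its first and last occurrences in the sequence are deletions, and in $I$ exactly if both are insertions. So $D$ and $I$ are found by sorting. The new layer is built in four steps.

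1. Use lookups to compute $R=(\operatorname{In}(D)\setminus(D\cup T))\cup I$, the set $X$ of Lemma 4(b), and the positions of all their endpoints and tree darts. By Lemma 4(a), $R$ meets the hypothesis of part (b). Remove repetitions, and store $D$ and $X$ in sorted arrays.
2. Build and store the table of Lemma 1(a), and use it to form the kernel. Compute $M$ by Borůvka's algorithm. In each of its at most $\log(n+1)$ rounds, every cluster selects its lightest outgoing edge, and clusters merge along the selected edges. For each kernel node $\alpha$, store the list $J(\alpha)$ of edges selected by the clusters that contain $\alpha$.
3. Build and store the tables of Lemma 1(b) for $T'=(T\setminus X)\cup M$.
4. Apply Theorem 2 to $H=(T\setminus D)\cup R$ and the new tour. The edges of $H\setminus T'$ are the kernel edges outside $M$. Store the tables for the resulting lists $L(e)$.

Writing $[v]$ for the kernel node that contains $v$, we define
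$$\operatorname{In}'(e)=(\operatorname{In}(e)\setminus D)\cup L(e),\qquad \operatorname{Out}'(v)=(\operatorname{Out}(v)\setminus X)\cup J([v]).$$
These lists are contained in $G'$ and $T'$, respectively. They are assembled only during a lookup.

**Condition (S1).** Let $r\in G'\setminus T'$. If $r\in H$, Theorem 2 provides the certificate. Otherwise, $r\in G\setminus T$ and $r\notin\operatorname{In}(D)$. Its old certificate then avoids $D$, and $r\in\operatorname{In}(e)\setminus D$ for every edge $e$ on it.

**Condition (S2).** Let $P$ be the path from $u$ to $v$ in $T'$, and let $e$ be its heaviest edge.

Suppose that $e\in T\setminus X$. Take the maximal subpath of $P$ that contains $e$ and consists of edges of $T$. Since $T'\setminus T\subseteq R$, its endpoints lie in $\{u,v\}\cup V(R)$. By the old condition (S2), $e$ is in the Out-list of one of them. As $e\notin X$ and $X\supseteq\operatorname{Out}(V(R))$, this endpoint is $u$ or $v$.

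Now suppose that $e\in M$. The edges of $P\cap M$ form the path from $[u]$ to $[v]$ in the tree $M$. In some round of Borůvka's algorithm, $e$ was selected by a cluster. If that cluster contained neither $[u]$ nor $[v]$, a second edge of the path would leave it. This edge would be lighter than $e$, contradicting the selection. Hence $e\in J([u])\cup J([v])$.

**Costs.** The layer adds at most $\kappa$ entries to an In-list and at most $\log(n+1)$ entries to an Out-list. This gives the stated lengths.

A lookup passes through the layers, starting at the base. In each layer, one round of searches translates the positions, finds the kernel nodes, tests membership in $X$ and $M$, and filters the lists. A second round locates $L(e)$. This gives the stated cost.

For height $O(\log n)$, a lookup therefore takes polylogarithmic time with $2^{O(\sqrt{\log n})}$ processors. Moreover, $|R|$ and $|X|$ are at most $b\cdot2^{O(\sqrt{\log n})}$. The bounds for the four steps follow from (P1), Lemma 1 and Theorem 2. ∎

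## 5 Maintaining minimum spanning forests

We can now state the main results. All algorithms are deterministic, and all bounds hold for every single batch and query.

**Theorem 5.** *Let $\varepsilon>0$ and $m\le2^{(\log n)^{1/3}}$. A minimum spanning forest can be maintained under batches of size $m$, and connectivity queries can be answered, with*
$$\text{time } O\!\left(1+\frac{\log m}{\log\log n}\right)\qquad\text{and work } O(n^\varepsilon).$$
*In particular, the time is constant for $m=(\log n)^{O(1)}$, and it is $O(\log\log n)$ for $m=(\log n)^{O(\log\log n)}$.*

**Theorem 6.** *For every $m\le n^2$, the same is possible in polylogarithmic time with work $m\cdot2^{O(\sqrt{\log n})}$. In particular, a sequential word RAM can maintain a minimum spanning forest with worst-case update time $2^{O(\sqrt{\log n})}$.*

We first show that a recent snapshot can always be kept available. Old layers cover many changes and are rebuilt slowly, while young layers cover few changes and are rebuilt quickly.

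**Lemma 7.** *Let $a$ be an integer with $2\le a\le n$, and let $h$ be the least positive integer with $\Lambda a^{h-1}\ge n^2$. With $O(hamK\Lambda)$ processors and constant time per batch, one can ensure that after each batch there is a snapshot of height at most $h$ that is fewer than $2\Lambda$ batches out of date.*

*Proof.* Step $t$ processes batch $t$ and records it in a log. Let $G_t$ be the resulting graph.

For $1\le i\le h$, *level* $i$ works in periods of $d_i=\Lambda a^{i-1}$ steps. During steps $jd_i+1,\dots,(j+1)d_i$, it constructs a snapshot of $G_{jd_i}$. Until its first snapshot is finished, the base snapshot counts as its latest one. After any step, the latest snapshot of level $i$ is thus fewer than $2d_i$ batches out of date.

A level $i<h$ takes the snapshot that is the latest of level $i+1$ when the period begins. It applies Theorem 3 to this snapshot and the missing batches, of which there are fewer than $2d_{i+1}=2ad_i$.

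Level $h$ applies Theorem 3 to the base snapshot and the insertion of all real edges of $G_{jd_h}$. It obtains their list by sorting its previous edge list together with the batches of the previous period. These are at most $n^2+md_h\le2md_h$ records. By downward induction, the snapshots of level $i$ have height at most $h-i+1$.

In either case, the computation of level $i$ takes time $O(\Lambda)$ with $2amKd_i$ processors. By (P4), $2amK\Lambda$ processors can simulate it in time $O(d_i)$. So it finishes within its period if it is advanced by a constant amount of time in each step. The levels run side by side.

It remains to bound the memory. A snapshot of level $i$ that is finished in step $\tau$ is not read after step $\tau+3d_i$. Indeed, it is superseded in step $\tau+d_i$. Every snapshot of level $i-1$ built on it is finished by then and, by induction, is out of use $3d_{i-1}\le2d_i$ steps later. Hence each level can use four memory areas in rotation. The log needs only the last $3d_h$ batches, and steps can be counted modulo $12d_h$. All addresses and counters therefore have $O(\log n)$ bits, for arbitrarily long change sequences. ∎

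*Proof (of Theorem 6).* Run the algorithm of Lemma 7 with $a=2$, so that $h\le3\log n$. When batch $t$ arrives, take the snapshot that was available after step $t-1$. Apply Theorem 3 to it twice, in scratch memory, once for $G_{t-1}$ and once for $G_t$. Each application involves at most $2\Lambda m$ changes.

Every edge on which $\operatorname{mst}(G_{t-1})$ and $\operatorname{mst}(G_t)$ differ occurs in one of the resulting sets $X$ and $M$. Test these edges for membership in both trees, and update their bits. A connectivity query is answered in the same way, with a probe edge as one more insertion. For $m=1$, a sequential simulation gives the last statement. ∎

For constant time, we cannot apply Theorem 3 to the last $2\Lambda$ batches, as it sorts lists of superpolylogarithmic length. Instead, we extract a much smaller kernel and solve it by exhaustive search. The next lemma is the small-structure argument of [7], which goes back to Nepomnjaščiĭ [23], with attention to the number of processors.

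**Lemma 8.** *Let $\delta>0$ and $s\le2^{\sqrt{\log n}}$. The minimum spanning forest of a multigraph with nodes in $\{0,\dots,s\}$, given by an edge list of length $s$, can be computed in time $O(1+\log s/\log\log n)$ with $n^{\delta+o(1)}$ processors.*

*Proof.* An edge is in the forest exactly if its endpoints are not connected by strictly lighter edges. For each edge in parallel, set up the reflexive adjacency matrix of the lighter edges. Let
$$z=\left\lfloor\frac{\delta\log n}{\lceil\log(s+1)\rceil}\right\rfloor=\Omega(\sqrt{\log n}).$$
A sequence of $z$ nodes is encoded by a number below $n^\delta$. In constant time, $z$ processors can test whether it is a walk. Testing all sequences at once raises the matrix to the Boolean power $z-1$. After $\lceil\log(s+1)/\log(z-1)\rceil$ repetitions, we have the transitive closure. ∎

**Lemma 9.** *Let $\delta>0$ and $b\le2^{O((\log n)^{1/3})}$. Suppose we are given a snapshot of $G$ of constant height, and a sequence of at most $b$ changes that turns $G$ into $G'$. Then lists $X,M$ of length $O(b^2\log n)$ with $\operatorname{mst}(G')=(\operatorname{mst}(G)\setminus X)\cup M$ can be computed in time $O(1+\log b/\log\log n)$ with $n^{\delta+o(1)}$ processors.*

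*Proof.* We use the notation of Lemma 4. By Theorem 3 and (P3), a lookup takes constant time with $n^{\delta+o(1)}$ processors. All lists below have length $n^{o(1)}$. We can therefore look up all their entries at once, compare all pairs of entries, and take minima by (P2), all in constant time.

1. Compute $D$ and $I$ from the first and last occurrences of each edge in the sequence.
2. Look up the edges of $D$, and then those of $\operatorname{In}(D)\setminus D$. For each endpoint of the latter edges, identify its component in $T\setminus D$ by the shortest enclosing span.
3. For each pair of distinct components, select the lightest edge of $\operatorname{In}(D)\setminus D$ that joins them, if there is one. Let $R$ consist of the selected edges and $I$. There are at most $b+1$ components, so $R$ occupies $O(b^2)$ array cells.
4. Use further lookups to compute $X=(D\cap T)\cup\operatorname{Out}(V(R))$ and the positions of its endpoints and darts. As the height is constant, $X$ occupies $O(b^2\log n)$ cells.
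5. Form the kernel. Name a component of $T\setminus X$ by the first cell of $X$ that holds the edge with the shortest enclosing span, or by $0$ if there is no such edge. Compute $M$ by Lemma 8.

All steps except the final application of Lemma 8 take constant time. By Lemma 4(b), it remains to show that $T'\subseteq(T\setminus D)\cup R$.

Let $r\in T'\setminus(T\cup I)$. By Lemma 4(a), $r\in\operatorname{In}(D)\setminus D$. The graph $G\setminus D$ contains all dummy edges and is a subgraph of both $G$ and $G'$. By (M2), its minimum spanning tree contains both $T\setminus D$ and $r$. By (M3), $r$ belongs to the minimum spanning tree of $(G\setminus D)/(T\setminus D)$. In that multigraph, $r$ is therefore not a loop and has no lighter parallel edge. Hence it is selected in step 3. ∎

*Proof (of Theorem 5).* Assume $\varepsilon\le1$ and let $\delta=\varepsilon/2$. Run the algorithm of Lemma 7 with $a=\lceil n^\delta\rceil$. Then $h\le2/\delta+2$ is constant, and $n^{\delta+o(1)}$ processors suffice.

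Handle batches and queries as in the proof of Theorem 6, but use Lemma 9 with $b=2\Lambda m+1$ in place of Theorem 3. Whether an edge belongs to $(T\setminus X)\cup M$ is decided in constant time by one lookup and by comparisons with the two lists. So the bits of the forest are updated in constant time as well.

Since $\log b=O(\log m+\log\log n)$, the time is as claimed. The work is $n^{\delta+o(1)}=O(n^\varepsilon)$. ∎

The same bounds carry over to the second problem studied in [27].

**Corollary 10.** *For every $\varepsilon>0$, the number of connected components and bipartiteness can be maintained under single edge changes in constant time with work $O(n^\varepsilon)$.*

*Proof.* A connectivity query before an insertion, or after a deletion, shows whether the number of components changes. A graph is bipartite exactly if its bipartite double cover has twice as many components as the graph itself. One edge change causes two changes in the cover. ∎

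## 6 Conclusion and discussion

For undirected reachability and minimum spanning forests, the depth bounds of [7] can be achieved with work $O(n^\varepsilon)$. The same construction gives subpolynomial deterministic worst-case update time using only sorting, Euler tours and Borůvka's algorithm.

Two questions remain open here. First, we prove no lower bound on the work, and it is unclear whether constant time is possible with work $n^{o(1)}$. Our lookups visit the layers one after the other, and reducing the work requires more layers. Second, the only superpolylogarithmic overhead in Theorem 6 is the bound $\kappa$ of Theorem 2. A version of that purely static theorem with polylogarithmic $\kappa$ would give deterministic polylogarithmic worst-case update time for minimum spanning forests.

## A Proof details for Section 2

*Proof (of Lemma 1).* Regard a tour as a cyclic successor map. To *switch* an edge means to exchange the successors of its two darts.

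Switching a tree edge $e$ splits the tour into two cycles. Once the darts of $e$ are dropped, these cycles are the restrictions of the tour to the two trees of $T-e$. They are tours of those trees.

Conversely, let $e=uv$ join two trees that have tours. Insert one dart of $e$ directly after $u$ and the other directly after $v$, and switch $e$. The two cycles merge. The items of the tree of $v$, enclosed by the new darts, now form a block directly after $u$, and symmetrically with $u$ and $v$ exchanged. For every old edge, the inserted block thus lies in the arc of the vertex to which it is attached. So the merged cycle is a tour.

A tour of $T'$ results from cutting all edges of $X$ and then linking all edges of $M$ in this way, with fresh darts for $M$. Switches of different edges commute. They also commute with inserting a dart of another edge directly after a vertex, and with dropping a dart of another edge. We may therefore insert all new darts first, then perform all switches simultaneously, and drop the old darts of $X$ last.

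To do so in parallel, cut the old tour at its starting point, before and after every dart of $X$, and after every endpoint of $M$. Together with the new darts, this gives $O(|X|+|M|+1)$ pieces. After sorting, the successor of each piece can be determined locally.

For (a), omit $M$ and switch only the edges of $X$. The cycles of pieces then correspond to the components of $T\setminus X$. Label them by (P1), and store the label with each piece.

For (b), the pieces form a single cycle. Give the old darts of $X$ length zero, and compute the new starting position of every piece by list ranking and prefix sums. Store the old pieces sorted by their old positions, each with its offset. Store the new darts in a separate sorted array with their positions. ∎
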